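# Tight Randomized Bounds for $k$-Taxi and Metric Allocation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $k$-taxi problem has an $O(\log^2 n)$-competitive randomized algorithm on every $n$-point metric space, for any number of taxis. This matches the known lower bound. The previous polylogarithmic guarantee, $O(\log^3\Delta\cdot\log^2(nk\Delta))$, depends on the aspect ratio $\Delta$, and the guarantees that avoid $\Delta$ are polynomial in $n$ or exponential in $k$. On ultrametrics we determine the ratio in both parameters: it is $\Theta(\min\{k,\log n\})$, whereas the previous bound in terms of $k$ was $2^k-1$. The same argument gives the optimal ratio $O(\log^2 n)$ for metric allocation with convex costs. For $\sigma$-smooth $k$-taxi instances, it lowers the ratio from $O(\log^5(k/\sigma))$ to $O(\log^2(k/\sigma))$.

## 1 Introduction

Many online problems ask us to move resources through a metric space as demand is revealed. For the two most studied ones, the value of randomization is now understood. Metrical task systems on $n$ points have competitive ratio $\Theta(\log^2 n)$ [BCLL21, CL22, BCR23]. For the $k$-server problem, a recent preprint [OAI26] matches the $\Omega(\log^2 k)$ lower bound of [BCR23].

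The $k$-taxi problem [FRR90, CK19] is much less well understood. Each request is a ride, and only the distance driven without a passenger is charged. The adversary can therefore rearrange the taxis for free, which makes the problem exponentially harder than $k$-server for deterministic algorithms [CK19]. The following randomized bounds apply to $n$-point metrics of aspect ratio $\Delta$.

| Competitive ratio | Source |
|---|---|
| $O(2^k\log n)$ | [CK19] |
| $O(n^2\log^2k\log n)$ | [BBCS21] |
| $2^{O(\sqrt{\log k\log\Delta})}\log_\Delta n$ | [BCN23] |
| $O(\log^3\Delta\log^2(nk\Delta))$ | [GKP24] |
| $9^{k-1}$ | [CHP26] |
| $O(\min\{k,\log n\}\cdot\log n)$ | this paper |

Finite metrics also govern the smoothed version of the problem. Coester and Umenberger [CU25] reduce $\sigma$-smooth instances to worst-case instances on $O(k/\sigma)$ points, and their ratio $O(\log^5(k/\sigma))$ is inherited from [GKP24]. We show that, as a function of $n$, the $k$-taxi problem is no harder than metrical task systems.

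**Tracking a Hidden Optimum.** By minimax, we may assume that the input distribution is known. The algorithm then knows the conditional law of the offline solution given the past. On a tree, it gives each subtree a cautious estimate of the offline amount there, and it changes these estimates as slowly as it can.

The closest earlier work is the tree allocation theorem for $k$-server in [OAI26], and our construction has the same architecture. In particular, the following ideas appear there:

- tracking the posterior of a hidden optimum;
- superadditive estimates built from convex functions of rank probabilities, with a slope that grows down the tree;
- lazily updated allowances, from which a shortfall is removed in slowly changing proportions;
- a separate rule for a dominant child.

Our Lemmas 10 and 11 are variants of lemmas in that paper. However, its slopes are set by posterior subtree sizes. Free rides change these sizes, so that theorem does not bound the cost of empty runs.

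We instead track *net flows*, which rides do not affect and which may be negative or arbitrarily large. Our rule never reads a taxi count or a slope. The slopes exist only in the analysis, so they may jump at every step at no cost. This gives $O(k)$ on trees of any size and depth, and $O(\log n)$ for any number of taxis. Since the construction accepts signed quantities, we can also apply it to the negated flow, which handles arbitrary convex costs.

**Further Related Work.** On ultrametrics, the ratio against adaptive online adversaries is $2^k-1$ [CK19]. Coester and Huang [CH26] obtain $O(2^k\log^2 m)$ on any metric when only $m$ distinct points occur. The deterministic $k$-server conjecture was proved in [CKZ26].

Bansal and Coester [BC22] introduced metric allocation as a common generalization of randomized metrical task systems and fractional $k$-server. They gave an $O(\log n)$-competitive algorithm for weighted stars. On general metrics, convex function chasing [Sel20] gives $O(n)$.

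### 1.1 Preliminaries

Let $(M,d)$ be a metric space with $n\ge2$ points, and let $\mathbf 1_u$ be the unit vector of $u\in M$. For $x\in\mathbb R^M$ with sum zero, $\operatorname{EM}(x)$ is the least cost of transporting its negative part to its positive part.

**$k$-Taxi.** There are $k$ taxis at given initial points. A request $(a_t,b_t)\in M^2$ is served by sending a taxi to $a_t$, at a cost equal to the distance driven. That taxi then moves to $b_t$ for free.

**Metric Allocation.** The algorithm maintains a probability vector $y(t)$ on $M$, with $y(0)$ given. Request $t$ consists of continuous convex functions $\varphi_{t,u}:[0,1]\to[0,\infty)$, one for each point $u$. The algorithm then chooses $y(t)$ and pays
$$\operatorname{EM}\big(y(t)-y(t-1)\big)+\sum_u\varphi_{t,u}(y_u(t)).$$
In [BC22], each request is one monotone function at one point.

**Competitive Ratio.** An algorithm $A$ is $c$-competitive if its expected cost satisfies $\operatorname{cost}(A,I)\le c\cdot\operatorname{opt}(I)+\alpha$ for every fixed request sequence $I$, with $\alpha$ independent of $I$. It is *strictly* $c$-competitive if $\alpha=0$.

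**Smooth Instances.** In the model of [CU25], $M$ is a bounded subset of a finite-dimensional normed space. Given the earlier requests, each of $a_t$ and $b_t$ has density at most $1/\sigma$ times the uniform density on a smallest ball containing $M$. Both costs are averaged over the instance.

**Trees.** An *HST* is a finite rooted tree with leaf set $M$ and a label $w_v>0$ on each internal node. We write $c\prec v$ if $c$ is a child of $v$, and require $w_c\le w_v/4$ for internal $c\prec v$. The distance between two leaves is the label of their lowest common ancestor. A finite ultrametric becomes an HST when its distances are rounded up to powers of $4$.

For a vector $z$ indexed by the nodes, let
$$\|z\|=\sum_{v\text{ internal}}w_v\sum_{c\prec v}|z_c| .$$
We view $x\in\mathbb R^M$ as such a vector by letting $x_v$ be its sum over the leaves below $v$. If $x$ has sum zero, then $\|x\|$ is its transport cost when the edges below $v$ have length $w_v$. Hence $\operatorname{EM}(x)\le\|x\|\le3\operatorname{EM}(x)$.

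If $z_{\rm root}=0$, then $\sum_{v\text{ internal}} w_v|z_v|\le\|z\|/4$. For such $z$ it follows that
$$\sum_{c\prec v}|z_c|\le2|z_v|+\kappa_v\ \text{ for all internal }v\quad\Longrightarrow\quad\|z\|\le2\sum_vw_v\kappa_v. \tag{1}$$

### 1.2 Our Results

**Theorem 1 ($k$-Taxi).** *Every $n$-point metric admits a strictly $O(\min\{k,\log n\}\cdot\log n)$-competitive randomized algorithm for $k$-taxi.*

**Theorem 2 (Ultrametrics).** *Every $n$-point ultrametric admits a strictly $O(\min\{k,\log n\})$-competitive randomized algorithm for $k$-taxi. The bound $O(k)$ also holds on infinite ultrametrics.*

**Theorem 3 (Metric Allocation).** *Metric allocation has a strictly $O(\log^2n)$-competitive deterministic algorithm on every $n$-point metric. On ultrametrics the ratio is $O(\log n)$.*

Bubeck, Coester and Rabani [BCR23] construct $n$-point metrics on which the $(n-1)$-server problem and metrical task systems have randomized ratio $\Omega(\log^2n)$. These are special cases of $k$-taxi and of metric allocation, respectively. Thus the worst-case ratio of both problems on $n$ points is $\Theta(\log^2 n)$.

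**Theorem 4 (Smooth Instances).** *Let $\Lambda=\log_2(2k/\sigma)$. There is an $O(\min\{\Lambda^2,k\Lambda,9^k\})$-competitive randomized algorithm for $\sigma$-smooth $k$-taxi instances that needs no information about $\sigma$.*

Theorem 2 is tight for every combination of the parameters.

**Theorem 5 (Lower Bound).** *For all $k,n\ge2$ there is an $n$-point ultrametric on which every randomized $k$-taxi algorithm has ratio $\Omega(\min\{k,\log n\})$.*

Our algorithms are obtained by minimax, and we claim no bound on their running time. We do not determine the ratio as a function of $k$ alone on general metrics, nor the optimal exponent in Theorem 4.

### 1.3 Organization

Section 2 derives the upper bounds from one statement about tracking a hidden flow. Section 3 proves that statement. Section 4 proves Theorem 5.

## 2 Basic Construction

### 2.1 Reduction to a Known Distribution

**Lemma 6.** *Fix either problem, a metric and an initial state. Suppose that for every finitely supported distribution of $I$, some online algorithm $A$ has $\mathbb E\operatorname{cost}(A,I)\le c\,\mathbb E\operatorname{opt}(I)$. Then there is a strictly $c$-competitive algorithm. Here algorithms are randomized for $k$-taxi and deterministic for metric allocation.*

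*Proof.* Describe a randomized taxi algorithm by the probabilities of using taxis $i_1,\dots,i_t$ on requests $r_1,\dots,r_t$. The only constraints are that these numbers are nonnegative, that the empty sequence has probability $1$, and that summing over $i_t$ gives the probability for the prefix. Describe an allocation algorithm by one probability vector per request sequence.

In both cases the algorithms form a compact convex set in the product topology, and $\operatorname{cost}(\cdot,I)$ is continuous and convex. By the minimax theorem [Sio58], any finitely many of the closed sets $\{A:\operatorname{cost}(A,I)\le c\operatorname{opt}(I)\}$ have a common point. By compactness, so do all of them. ∎

### 2.2 Tracking a Hidden Flow

Fix an HST with $n$ leaves and a finite probability space with a filtration $\mathcal H_0\subseteq\dots\subseteq\mathcal H_T$. A process is *adapted* if its value at time $t$ is determined by $\mathcal H_t$. We write
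$$\partial z(t)=z(t)-z(t-1),\qquad \operatorname{mov}(z)=\mathbb E\sum_t\|\partial z(t)\|,$$
with the absolute value in place of the norm for scalar processes.

A *flow* is a process $Z(t)\in\mathbb R^M$ with sum zero and $Z(0)=0$. It need not be adapted. It has *width at most $k$* if it is integral and there are adapted integer vectors $D(t)\le Z(t)$ with $\sum_{u\in M}(Z_u(t)-D_u(t))\le k$.

For a finitely supported real random variable $Z$, let $\operatorname{med}(Z)$ be its smallest median. Let $L(Z)$ be the mean of the law $Q$ given by
$$Q([\theta,\infty))=\big(1-2\,\mathbb P(Z<\theta)\big)_+^3 .$$
The function $(1-2p)_+^3$ is $6$-Lipschitz, so $Q$ gives each value at most six times its original probability. Hence $L(Z)$ lies in the convex hull of the support of $Z$, and Jensen's inequality gives
$$\varphi(L(Z))\le6\,\mathbb E\varphi(Z)\qquad\text{for every convex }\varphi\ge0. \tag{2}$$
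When such a functional is applied to $Z_v(t)$, we always use the conditional law given $\mathcal H_t$.

**Proposition 7.** *Let $Z$ be a flow and let $\ell=\log_2n$. If $Z$ has width at most $k$, we may instead take $\ell=k$. There is an adapted process $z$, indexed by the nodes, with $z(0)=0$ and $z_{\rm root}=0$, such that:*

1. *$z_v\ge\sum_{c\prec v}z_c$ for every internal node $v$ at all times;*
2. *$L(Z_v)\le z_v\le\operatorname{med}(Z_v)$ for every node $v$ at all times;*
3. *$\operatorname{mov}(z)\le O(\ell)\cdot\operatorname{mov}(Z)$.*

The proof is in Section 3. The next lemma turns $z$ into a flow.

**Lemma 8.** *Let $z\le\bar z$ be adapted node processes that vanish at time $0$ and at the root. Suppose that $z_v\ge\sum_{c\prec v}z_c$ and $\bar z_v\le\sum_{c\prec v}\bar z_c$ for internal $v$. Then there is an adapted flow $x$ with $z\le x\le\bar z$ and $\operatorname{mov}(x)\le4\operatorname{mov}(z)+4\operatorname{mov}(\bar z)$. The same holds with $\bar z$ omitted throughout.*

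*Proof.* Define $x(t)$ from the root down, starting with $x_{\rm root}=0$. At node $v$, first project each $x_c(t-1)$ onto $[z_c(t),\bar z_c(t)]$. Then move these values in a common direction, within their intervals, until they sum to $x_v(t)$. This is possible because $\sum_cz_c\le x_v\le\sum_c\bar z_c$. We obtain
$$\sum_c|\partial x_c|\le|\partial x_v|+2\sum_c\big(|\partial z_c|+|\partial\bar z_c|\big),$$
and (1) finishes the proof. ∎

### 2.3 Rounding

We use the balanced rounding of [BBMN15] and include a proof for signed vectors. Let $x\in\mathbb R^M$ have sum zero. A *rounding* of $x$ is a random integer vector $X$ with $\mathbb EX=x$ and $X_v\in\{\lfloor x_v\rfloor,\lceil x_v\rceil\}$ at every node.

**Lemma 9.** *If $x,x'$ have sum zero, any rounding $X$ of $x$ can be coupled with a rounding $X'$ of $x'$ so that $\mathbb E\|X'-X\|\le13\|x'-x\|$.*

*Proof.* Decompose $x'-x=\sum_i\mu_iP_i$, where $\mu_i\ge0$, each $P_i$ moves one unit between two leaves, and no edge is used in both directions. Put $Y=X+\sum_iN_iP_i$, where $N_i\in\{\lfloor\mu_i\rfloor,\lceil\mu_i\rceil\}$ has mean $\mu_i$. Then $\mathbb EY=x'$ and $\mathbb E|Y_v-X_v|=|x'_v-x_v|$.

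Let $\phi_v$ be the distance to the interval $[\lfloor x'_v\rfloor,\lceil x'_v\rceil]$, and define the imbalance
$$B(Y)=\mathbb E\sum_{v}w_v\sum_{c\prec v}\phi_c(Y_c).$$
Since $\phi_v$ is affine between consecutive integers, $\mathbb E\phi_v(X_v)=\phi_v(x_v)\le|x_v-x'_v|$. Thus $B(Y)\le2\|x'-x\|$.

Consider all couplings of $Y$ with an integer vector $X'$ that has sum zero, has mean $x'$, and lies in a fixed finite box containing the support of $Y$. Choose one that minimizes $\mathbb E\|X'-Y\|+6B(X')$. Comparison with $X'=Y$ gives $\mathbb E\|X'-Y\|\le12\|x'-x\|$. It remains to show that $B(X')=0$.

Otherwise, let $v$ be a highest node with $\mathbb E\phi_v(X'_v)>0$, and let $w$ be the label of its parent. Since $\mathbb EX'_v=x'_v$, there are outcomes $U,V$ of $X'$ with $U_v>x'_v>V_v$, at least one of them outside the interval. In particular, $U_v\ge V_v+2$. At the parent, $U$ and $V$ differ by at most $1$, so some sibling $v'$ has $U_{v'}<V_{v'}$.

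Descend from $v$ to a leaf through nodes where $U>V$, and from $v'$ to a leaf through nodes where $U<V$. On a small probability mass $\epsilon$ of the outcome $U$, move one unit from the first leaf to the second. On mass $\epsilon$ of $V$, do the reverse.

This preserves the mean. At each affected node, the two new values have the same sum as the old ones and lie between them. So we stay in the box, and by convexity no term of $B$ increases. The term of $v$ decreases by at least $\epsilon w$, while $\mathbb E\|X'-Y\|$ increases by at most $2\epsilon\cdot\frac83w<6\epsilon w$. This contradicts minimality. ∎

### 2.4 Putting it all Together

By Lemma 6, we may fix a finitely supported input distribution. Let $\mathcal H_t$ be generated by the first $t$ requests, padding short sequences with idle rounds. Fix an optimal solution for each sequence.

*Proof of Theorem 2.* Only finitely many points occur, so at the loss of a factor $4$ we may work on an HST. Let $C_0$ count the initial taxis at each point, and let $o_t$ be the point from which the optimum sends a taxi to $a_t$. Define
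$$Z(t)=\sum_{j\le t}(\mathbf 1_{a_j}-\mathbf 1_{o_j}),\qquad D(t)=\sum_{j\le t}\mathbf 1_{a_j}-\sum_{j<t}\mathbf 1_{b_j}-C_0,$$
and keep both unchanged in idle rounds. For $t\ge 1$, the vector $Z(t)-D(t)$ counts the $k-1$ offline taxis that do not serve request $t$. Hence $Z$ has width at most $k$. Moreover, $\operatorname{mov}(Z)\le3\,\mathbb E\operatorname{opt}$.

Apply Proposition 7 with $\ell=\min\{k,\log_2n\}$, and then Lemma 8. We obtain an adapted flow $x$ with $x_u\ge L(Z_u)\ge D_u$ at every leaf. Applying Lemma 9 at each step gives, online, integer vectors $X(t)\ge D(t)$ with $X(0)=0$ and expected movement $O(\ell)\,\mathbb E\operatorname{opt}$.

These vectors describe a taxi algorithm. Round $t$ starts in configuration $X(t-1)-D(t)+\mathbf 1_{a_t}$, which is $C_0$ for $t=1$. Move to $X(t)-D(t)+\mathbf 1_{a_t}$, at cost at most $\|\partial X(t)\|$. This configuration has a taxi at $a_t$, and the ride leads to the starting configuration of round $t+1$. Finally, postpone each taxi's empty moves until it serves a request. By the triangle inequality, this does not increase the cost. ∎

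*Proof of Theorem 1.* By [FRT04], there is a random ultrametric $d'\ge d$ on $M$ with $\mathbb E\,d'(u,u')\le O(\log n)\,d(u,u')$ for all $u,u'$. Sample it and run the algorithm of Theorem 2. The online cost under $d$ is at most that under $d'$, and the expected optimum under $d'$ is $O(\log n)\operatorname{opt}$. ∎

*Proof of Theorem 3.* On an HST, let $y^*$ be the optimal allocation and put $Z(t)=y^*(t)-y(0)$. Apply Proposition 7 to $Z$ to obtain $z$, and to $-Z$ to obtain $-\bar z$. Since $\operatorname{med}(Z_v)\le-\operatorname{med}(-Z_v)$, we have $z\le\bar z$. Lemma 8 gives an adapted flow $x$ with
$$L(Z_u)\le x_u\le-L(-Z_u),\qquad \operatorname{mov}(x)\le O(\log n)\operatorname{mov}(Z).$$

Play $y(t)=y(0)+x(t)$. This is a probability vector, because $x$ has sum zero and $x_u$ lies in the convex hull of the conditional support of $Z_u$. A convex function on an interval is maximized at an endpoint. So (2), applied to $Z_u$ and to $-Z_u$, gives
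$$\varphi_{t,u}(y_u(t))\le6\,\mathbb E\big[\varphi_{t,u}(y^*_u(t))\mid\mathcal H_t\big].$$
Lemma 6 now yields the ratio $O(\log n)$ on ultrametrics.

For a general metric, average these algorithms' allocations over the random ultrametric of [FRT04]. Both cost terms are convex, so the ratio is $O(\log^2n)$. ∎

### 2.5 Smooth Instances and Unknown $\sigma$

We use two facts from [CU25, Section 2].

- For known $\sigma$, there is a set of $O(k/\sigma)$ points such that any $c$-competitive $k$-taxi algorithm on this set yields an $O(c)$-competitive algorithm for $\sigma$-smooth instances.
- On a bounded metric, the method of [BB00] combines finitely many $k$-taxi algorithms into one whose expected cost is at most twice that of the best, plus a constant.

*Proof of Theorem 4.* For known $\sigma$, the first fact and Theorem 1 give the ratio $O(\min\{\Lambda^2,k\Lambda\})$. Take these algorithms for $\sigma_i=2^{-2^i}$, where $1\le i\le\lceil k\log_2 9\rceil$. Combine them with the algorithm of [CHP26], which is $9^{k-1}$-competitive on every metric.

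If $\sigma_i\le\sigma$ for some $i$, then for the least such $i$ the instance is $\sigma_i$-smooth and $\log(2k/\sigma_i)=O(\Lambda)$. Otherwise $\Lambda\ge9^k$, and the algorithm of [CHP26] gives the claimed bound. ∎

## 3 Bounding the Tracking Cost

This section proves Proposition 7. Each node receives an *allowance*. If the allowances of some siblings exceed their parent's amount, the shortfall is divided among them, roughly in proportion to their uncertainty.

### 3.1 Cautious Estimates

For $p\in[0,1]$, write $\psi=(1-2p)_+$ and define
$$f(p)=3\psi^2-2\psi^3,\qquad g(p)=\psi^2-\psi^3 .$$
Both functions are continuously differentiable, with $f'=-12\psi(1-\psi)$ and $g'=-4\psi+6\psi^2$. Therefore
$$|f'|\le12\sqrt g,\qquad |g'|\le2,\qquad f'\text{ is 24-Lipschitz},\qquad g'\text{ is 16-Lipschitz}. \tag{3}$$

For a finitely supported random variable $Z$, let
$$F(Z)=\int_{\mathbb R}\Big(f\big(\mathbb P(Z<\theta)\big)-\mathbb 1[\theta\le0]\Big)d\theta,\qquad G(Z)=\int_{\mathbb R}g\big(\mathbb P(Z<\theta)\big)\,d\theta .$$
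The quantity $G(Z)\ge0$ measures the uncertainty below the median. For a *slope* $\beta$, put $L_\beta=F-\beta G$. This is nonincreasing in $\beta$, and $L_\beta(0)=0$. Since $f-3g=\psi^3$, we have $L_3=L$.

**Lemma 10.** *For $\beta\in[2,3]$ and any jointly distributed $Z,Z'$, we have $L_\beta(Z+Z')\ge L_\beta(Z)+L_\beta(Z')$.*

*Proof.* The function $l=f-\beta g=(3-\beta)\psi^2+(\beta-2)\psi^3$ is convex, has $l(0)=1$, and satisfies $l(p)=\int_0^{1/2}(\tau-p)_+\,l''(\tau)\,d\tau$. Since $\mathbb P(Z<\theta)$ is nondecreasing in $\theta$,
$$\int_{\mathbb R}\Big(\big(\tau-\mathbb P(Z<\theta)\big)_+-\tau\,\mathbb 1[\theta\le0]\Big)d\theta=\max_{a\in\mathbb R}\big(\tau a-\mathbb E(a-Z)_+\big).$$
This is the variational formula of [RU00]. The right side is superadditive in $Z$, because $(a+a'-Z-Z')_+\le(a-Z)_++(a'-Z')_+$. Integrating against $l''(\tau)\ge0$ proves the lemma. ∎

### 3.2 Allowances

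For an adapted scalar process $y$, define
$$\operatorname{drift}(y)=\mathbb E\sum_t\big|\mathbb E[\partial y(t)\mid\mathcal H_{t-1}]\big| .$$
This is a seminorm. If $a$ is adapted and $|a|\le K$, then
$$\mathbb E\sum_ta(t-1)\,\partial y(t)\le K\operatorname{drift}(y). \tag{4}$$

**Lemma 11.** *Let $Z$ be a scalar process with $Z(0)=0$, not necessarily adapted, and let $\delta\in(0,1]$. Write $F(t)=F(Z(t))$ and $G(t)=G(Z(t))$. Then $\operatorname{drift}(G)\le10\operatorname{mov}(Z)$. Moreover, there is an adapted process $\hat F$ with $\hat F(0)=0$ and*
$$|\hat F-F|\le\delta G,\qquad\hat F\le\operatorname{med}(Z),\qquad\operatorname{mov}(\hat F)\le\frac{504}\delta\operatorname{mov}(Z).$$

*Proof.* Fix $\theta$, and put $p(t)=\mathbb P(Z(t)<\theta\mid\mathcal H_t)$ and $d_\theta=\operatorname{drift}(p)$. By the tower property, $d_\theta$ is at most the expected number of changes of $\mathbb 1[Z(t)<\theta]$. Hence
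$$\int d_\theta\,d\theta\le\operatorname{mov}(Z). \tag{5}$$

The process $p(1-p)$ starts at $0$ and is nonnegative. Its increments are $(1-2p(t-1))\,\partial p(t)-(\partial p(t))^2$. By (4),
$$\mathbb E\sum_t(\partial p(t))^2\le d_\theta. \tag{6}$$
Taylor's formula and (3) now give $\operatorname{drift}(g(p))\le2d_\theta+8d_\theta$. Integrating over $\theta$ proves the first claim.

Next, maintain a reference value $\hat p$ with $\hat p(0)=p(0)$. At time $t$, let $J=|f(\hat p(t-1))-f(p(t))|$. If $J>\delta g(p(t))$, *reset* $\hat p(t)=p(t)$. Otherwise leave $\hat p$ unchanged.

Write $h(t)=p(t)-\hat p(t-1)$. At a reset, (3) gives
$$J\le12\sqrt{J/\delta}\,|h|+12h^2\le J/2+84h^2/\delta,$$
so $J\le168h^2/\delta$. With $e=p-\hat p$, we have
$$h(t)^2-e(t-1)^2=2e(t-1)\,\partial p(t)+(\partial p(t))^2.$$
Also $e(t)=0$ at resets, and $e(t)=h(t)$ otherwise. Summing over $t$ and using (4) and (6), the expected sum of $h^2$ over all resets is at most $3d_\theta$. Thus $\operatorname{mov}(f(\hat p))\le504\,d_\theta/\delta$.

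Define $\hat F=\int(f(\hat p_\theta)-\mathbb 1[\theta\le0])\,d\theta$. The integrand is a step function of bounded support. The bound on $|\hat F-F|$ follows from the reset rule, and the movement bound follows from (5).

For $\theta>\operatorname{med}(Z)$ we have $p\ge1/2$. Then $f(p)=g(p)=0$, which forces $f(\hat p)=0$. Since $f\le1$ everywhere, $\hat F\le\operatorname{med}(Z)$. ∎

### 3.3 Proportions

**Lemma 12.** *Let $G_c$ be finitely many nonnegative adapted processes that start at $0$. Put $W=\sum_cG_c$ and $\gamma_c=G_c/W$, with $\gamma_c=0$ if $W=0$. Let $\eta_c\in[\delta,1]$ and $\varepsilon_c>0$ be constants with $\ln(1+1/\varepsilon_c)\le2\eta_c/\delta$. Then there are adapted processes $q_c$ with*
$$0\le q_c\le\gamma_c\le q_c+\eta_c(q_c+\varepsilon_c) \tag{7}$$
*and*
$$\mathbb E\sum_tW(t)\sum_c|\partial q_c(t)|\le\frac{12}\delta\sum_c\operatorname{drift}(G_c).$$

*Proof.* Condition (7) confines $q_c$ to a nonempty interval. Let $q_c(0)=0$, and let $q_c(t)$ be the point of this interval closest to $q_c(t-1)$. Consider the potential
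$$\Phi=\sum_c\int_0^{q_c}\Big(\frac{W\zeta-G_c}{\eta_c(\zeta+\varepsilon_c)}+\frac W2\Big)d\zeta .$$
The integrand is at least $W/2$ above the interval and at most $-W/2$ below it. So the update of $q$ at time $t$ lowers $\Phi$ by at least $\frac12W(t)\sum_c|\partial q_c(t)|$.

For fixed $q$, the potential has the form $AW-\sum_cB_cG_c$, where
$$0\le A\le\frac2\delta\sum_cq_c\le\frac2\delta,\qquad 0\le B_c=\frac{\ln(1+q_c/\varepsilon_c)}{\eta_c}\le\frac2\delta.$$
At each step, first update $W$ and the $G_c$ while holding $q=q(t-1)$. By (4), these updates raise $\Phi$ by at most $\frac4\delta\sum_c\operatorname{drift}(G_c)$ in total expectation.

Finally, $\Phi(0)=0$ and $\mathbb E\Phi(T)\ge-\frac2\delta\mathbb EW(T)\ge-\frac2\delta\sum_c\operatorname{drift}(G_c)$. Combining the three estimates proves the lemma. ∎

### 3.4 Dividing the Shortfall

Set $\delta=1/(100\ell)$. For every node $c$, let $F_c,G_c,\hat F_c$ be the processes that Lemma 11 associates with $Z_c$. We define $z$ from the root down. Put $z_{\rm root}=0$, and at an internal node $v$ put
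$$S=\Big(\sum_{c\prec v}\hat F_c-z_v\Big)_+,\qquad z_c=\hat F_c-s_cS. \tag{8}$$
The shares $s_c\ge0$ come from applying Lemma 12 to the children of $v$, by one of two rules.

**Width Rule ($\ell=k$).** Take $\eta_c=\delta$ and $\varepsilon_c=1$. Let $s_c=q_c/\max\{\frac12,\sum_{c'}q_{c'}\}$.

**Size Rule ($\ell=\log_2n$).** Let $\pi_c$ be the fraction of the leaves of $v$ that lie below $c$, and put $\lambda_c=\log_2(1/\pi_c)$. Fix a child $h$ with the most leaves. For $c\ne h$ we have $\lambda_c\ge1$, and we take
$$\eta_c=\delta\lambda_c\le\tfrac1{100},\qquad\varepsilon_c=\pi_c/\lambda_c.$$
These choices follow the weights used for task systems in [CL22]. They are admissible because $1+\lambda2^\lambda\le4^\lambda$ for $\lambda\ge1$. For $h$, take $\eta_h=\delta$ and $\varepsilon_h=1$. Let
$$s_c=(1+4\delta)(1+\eta_c)\,q_c\quad(c\ne h),\qquad s_h=\Big(1-\sum_{c\ne h}s_c\Big)_+ .$$

Under either rule,
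$$\sum_cs_c\le2\qquad\text{and}\qquad\sum_c|\partial s_c|\le4\sum_c|\partial q_c|. \tag{9}$$

**Lemma 13.** *At every time there are slopes $\beta_v\in[2,3]$ with $z_v\ge L_{\beta_v}(Z_v)$ for all nodes $v$. Moreover, every internal node has $S\le4W$ and $z_v\ge\sum_{c\prec v}z_c$.*

*Proof.* Fix a time and a history. We first choose the slopes, starting with $\beta_{\rm root}=2$.

Under the size rule, put $\beta_c=\beta_v+26\delta\lambda_c$ for $c\prec v$. The $\lambda_c$ on a path from the root sum to at most $\log_2n$, so all slopes are at most $3$.

Under the width rule, call a node $c$ *active* if $G_c>0$. Then some $\theta$ satisfies $0<\mathbb P(Z_c<\theta)<1/2$. Since $Z_c\ge D_c$, this forces $\theta>D_c$, and integrality gives $\mathbb E(Z_c-D_c)>1/2$. Hence at most $2k$ active nodes can have pairwise disjoint subtrees.

Let $m_v\le2k$ be the number of active children of $v$, and put $\beta_c=\beta_v+34\delta(m_v-1)_+$. On a path from the root, node $v$ has at least $m_v-1$ active children off the path, and all these children have disjoint subtrees. So every slope is at most $2+68\delta k\le3$.

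We now argue by induction from the root, where $z_{\rm root}=0=L_2(Z_{\rm root})$. Assume that $z_v\ge L_\beta(Z_v)$, where $\beta=\beta_v$. Write $e_c=\hat F_c-F_c$, so that $|e_c|\le\delta G_c$. Lemma 10 gives $z_v\ge\sum_cF_c-\beta W$, and therefore
$$S\le\beta W+\sum_ce_c\le(\beta+\delta)W\le4W. \tag{10}$$
If $W=0$, then $S=0$ and $z_c=F_c=L_{\beta_c}(Z_c)$, so all claims at $v$ hold.

Assume now that $W>0$. By (8) and (10), for any $\xi\ge0$,
$$s_c\le(1+\xi)\gamma_c\quad\Longrightarrow\quad z_c\ge F_c-(\beta+2\delta+4\xi)\,G_c. \tag{11}$$
Also, $z_v\ge\sum_cz_c$ holds whenever $\sum_cs_c\ge1$.

*Width rule.* Write $m=m_v$. By (7), $\sum_cq_c\ge1-2\delta m\ge\frac12$. Hence $\sum_cs_c=1$ and $s_c\le(1+4\delta m)\gamma_c$. If $m\ge2$, then $2\delta+16\delta m\le34\delta(m-1)$, and (11) completes the step.

If $m=1$, each inactive child receives $F_c=L_\beta(Z_c)$. The active child $c$ has $s_c=1$, so it receives
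$$\min\Big\{\hat F_c,\ z_v-\sum_{c'\ne c}F_{c'}\Big\}\ge F_c-\beta G_c .$$
Thus the slope need not grow at $v$.

*Size rule.* Here $\sum_cs_c\ge1$ by definition. For $c\ne h$ we have $s_c\le(1+6\eta_c)\gamma_c$ and $2\delta+24\eta_c\le26\delta\lambda_c$, so (11) applies. If $s_h=0$, then $z_h=\hat F_h\ge F_h-\delta G_h$, which suffices.

Suppose that $s_h>0$, and let $\omega=1-\gamma_h$. By (7) and $\eta_c\varepsilon_c=\delta\pi_c$,
$$2\omega\ \ge\ 1-s_h\ \ge\ (1+4\delta)\big(\omega-\delta(1-\pi_h)\big)\ \ge\ \omega+4\delta\omega-2\delta(1-\pi_h).$$
Since $1-\pi_h\le\min\{1,\lambda_h\}$, we have $1-\pi_h\le\lambda_h\gamma_h+\omega$. Consequently,
$$s_h\le(1+2\delta\lambda_h)\gamma_h-2\delta\omega .$$
Using the first inequality of (10) and $2\le\beta\le3$, we conclude that
$$\begin{aligned}
z_h&\ge F_h+(1-s_h)e_h-s_h(\beta W+\delta\omega W)\\
&\ge F_h-3\delta\omega W-\beta s_hW\\
&\ge F_h-\beta(1+2\delta\lambda_h)G_h\ \ge\ L_{\beta_h}(Z_h). \qquad ∎
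\end{aligned}$$

*Proof of Proposition 7.* At time $0$ all allowances vanish, so $z(0)=0$. Lemma 13 gives item 1 and the bound $z_v\ge L_3(Z_v)=L(Z_v)$. The other half of item 2 is trivial at the root, and elsewhere follows from $z_c\le\hat F_c\le\operatorname{med}(Z_c)$.

For item 3, equation (8) gives $|\partial S|\le|\partial z_v|+\sum_c|\partial\hat F_c|$ and
$$\partial z_c(t)=\partial\hat F_c(t)-s_c(t-1)\,\partial S(t)-S(t)\,\partial s_c(t).$$
By (9) and $S\le4W$,
$$\sum_{c\prec v}|\partial z_c(t)|\le2|\partial z_v(t)|+3\sum_{c\prec v}|\partial\hat F_c(t)|+16\,W(t)\sum_{c\prec v}|\partial q_c(t)|.$$
By Lemmas 11 and 12, the last two terms have expected sum $O(1/\delta)\sum_{c\prec v}\operatorname{mov}(Z_c)$ over all times. Applying (1) at each time yields
$$\operatorname{mov}(z)\le O(1/\delta)\sum_vw_v\sum_{c\prec v}\operatorname{mov}(Z_c)=O(\ell)\operatorname{mov}(Z). \qquad ∎$$

## 4 Lower Bound

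We prove Theorem 5 through chasing small sets. The recursion uses the random-walk idea of [BKRS00, BCR23]. The reduction to $k$-taxi follows the connection with layered graph traversal found in [CK19].

### 4.1 Chasing Small Sets

A player sees a sequence of nonempty sets, each obtained from the previous one by adding or deleting a point. The player must always occupy a point of the current set, and pays for its movement.

**Lemma 14.** *For $j\ge1$, let $\rho_j=1+(j-1)/256$. There are an ultrametric $M_j$ on $2^j$ points, a base point $s$, a number $A_j>0$, and a random sequence $I_j$ of fixed length such that:*

- *$I_j$ starts and ends with $\{s\}$, and its sets have at most $j+1$ points;*
- *every online player has expected cost at least $A_j$;*
- *$\mathbb E\operatorname{opt}(I_j)\le A_j/\rho_j$.*

*Proof.* For $j=1$, take two points at distance $1$. Force the player to the other point and back, and put $A_1=2$.

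For the inductive step, write $A=A_j$ and $\rho=\rho_j$. Let $B$ be the length of $I_j$ times the diameter of $M_j$. Choose an integer $m$ with $mA\ge B$. The space $M_{j+1}$ consists of two copies of $M_j$ at distance $2mA$, with base points $s$ and $s'$.

The sequence adds $s'$, plays $N=\lceil32\rho\rceil^2$ blocks, and deletes $s'$. Each block picks a side by a fair coin and plays $m$ independent copies of $I_j$ there. The base point of the other side stays in the set.

With probability $1/2$, a block is played on the side where the online player stands. In that case, consider a copy of $I_j$ that begins before the player has left this side. Its cost during the copy until it leaves, plus $B$ if it does leave, has expectation at least $A$. Indeed, $B$ would pay for finishing the copy without leaving.

Leaving costs $2mA\ge B+mA$, which covers this charge and also $A$ for each later copy. So the block costs at least $mA$ in expectation, and we may take $A_{j+1}=NmA/2$.

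The offline player uses the side that is chosen less often. A sum of $N$ random signs has expected absolute value at least $\sqrt N/2$, so this side has at most $(N-\sqrt N/2)/2$ blocks in expectation. Travelling there and back costs at most $4mA$. Since $32\rho\le\sqrt N\le33\rho$,
$$\frac{\mathbb E\operatorname{opt}(I_{j+1})}{A_{j+1}}\le\frac1\rho-\frac1{2\rho\sqrt N}+\frac8N\le\frac1\rho-\frac1{256\rho^2}\le\frac1{\rho_{j+1}}. \qquad ∎$$

### 4.2 $k$-Taxi

We may assume that an algorithm uses a taxi already at the pick-up point whenever it has one. To see this, simulate an arbitrary algorithm, and use the minimum matching cost between the two configurations as a potential. A simulated move to $a_t$ raises the potential by at most its cost. If we have no taxi at $a_t$, we send the one matched to it, and the potential drops by our cost. The common ride leaves the potential unchanged.

Let $j=\min\{k-1,\lfloor\log_2n\rfloor\}$, and pad $M_j$ to $n$ points with distant, unused points. Start all taxis at $s$. We maintain a multiset $U$ of size $k+1$ whose support is the current set of $I_j$. Each ride $(u,v)$ that we issue replaces one copy of $u$ in $U$ by $v$.

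- To add $v$, issue $(u,v)$ for a point $u$ that occurs at least twice in $U$. Such a point exists because the support has at most $k$ points.
- To delete $u$, issue $(u,v)$ once for each copy of $u$, where $v$ is another point of the support.

By induction, the taxi configuration is always $U$ with one element removed, which we call the *hole*. The algorithm pays only when the last copy of the hole's point is requested. The hole then moves to the point from which a taxi is sent, and the cost is the distance it moves. Thus every online taxi algorithm gives an online player of the same cost.

Conversely, an optimal offline player may be assumed to move only when its point is deleted. It then gives a taxi solution of the same cost.

Every copy of $I_j$ ends with all taxis at $s$, so independent repetitions make any additive constant negligible. By Lemma 14, the competitive ratio is at least $\rho_j=\Omega(\min\{k,\log n\})$. This proves Theorem 5. ∎

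## References

- [BB00] A. Blum, C. Burch. On-line learning and the metrical task system problem. *Machine Learning*, 2000.
- [BBCS21] S. Bubeck, N. Buchbinder, C. Coester, M. Sellke. Metrical service systems with transformations. *ITCS*, 2021.
- [BBMN15] N. Bansal, N. Buchbinder, A. Mądry, J. Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. *J. ACM*, 2015.
- [BC22] N. Bansal, C. Coester. Online metric allocation and time-varying regularization. *ESA*, 2022. arXiv:2111.15169.
- [BCLL21] S. Bubeck, M. B. Cohen, J. R. Lee, Y. T. Lee. Metrical task systems on trees via mirror descent and unfair gluing. *SIAM J. Comput.*, 2021.
- [BCN23] N. Buchbinder, C. Coester, J. Naor. Online $k$-taxi via Double Coverage and time-reverse primal-dual. *Math. Program.*, 2023.
- [BCR23] S. Bubeck, C. Coester, Y. Rabani. The randomized $k$-server conjecture is false! *STOC*, 2023.
- [BKRS00] A. Blum, H. Karloff, Y. Rabani, M. Saks. A decomposition theorem for task systems and bounds for randomized server problems. *SIAM J. Comput.*, 2000.
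- [CH26] C. Coester, Y. Huang. Online monotone metric embeddings. arXiv:2604.27059, 2026.
- [CHP26] C. Coester, Y. Huang, T.-Y. Poon. The online $k$-taxi problem is competitive on all metrics. arXiv:2611.06684, 2026.
- [CK19] C. Coester, E. Koutsoupias. The online $k$-taxi problem. *STOC*, 2019.
- [CKZ26] C. Coester, E. Koutsoupias, M. Zbysiński. The $k$-server conjecture is true. arXiv:2609.15979, 2026.
- [CL22] C. Coester, J. R. Lee. Pure entropic regularization for metrical task systems. *Theory of Computing*, 2022.
- [CU25] C. Coester, J. Umenberger. Smoothed analysis of online metric problems. arXiv, July 2025.
- [FRR90] A. Fiat, Y. Rabani, Y. Ravid. Competitive $k$-server algorithms. *FOCS*, 1990.
- [FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *J. Comput. Syst. Sci.*, 2004.
- [GKP24] A. Gupta, A. Kumar, D. Panigrahi. Poly-logarithmic competitiveness for the $k$-taxi problem. *SODA*, 2024.
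- [OAI26] OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math, September 2026.
- [RU00] R. T. Rockafellar, S. Uryasev. Optimization of conditional value-at-risk. *J. Risk*, 2000.
- [Sel20] M. Sellke. Chasing convex bodies optimally. *SODA*, 2020.
- [Sio58] M. Sion. On general minimax theorems. *Pacific J. Math.*, 1958.
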